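\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\GQ}{G_{\mathbb{Q}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}[1]{\operatorname{Aut}_{#1}(\Qbar)}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Code}{\operatorname{Code}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bfd}{\boldsymbol{d}}
\newcommand{\set}[2]{\{#1 : #2\}}

\begin{document}

\title{Definability and Elementary Subgroups for the
Absolute Galois Group of the Rationals}
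\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The absolute Galois group of $\Q$ may be regarded as an abstract group,
without its topology or its action on the algebraic numbers. We prove that
first-order formulas recover both, and that, with two parameters, the group is
bi-interpretable with second-order arithmetic. It follows that all of its
abstract automorphisms are inner, and that it is not elementarily equivalent
to its subgroup of computable elements. We also classify its elementary
subgroups, and show that each number field is determined by a single
first-order sentence about its absolute Galois group.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many questions about computable algebraic fields are questions about one
group, the group $\GQ$ of automorphisms of the field $\Qbar$ of algebraic
numbers. By Rabin's Theorem \cite{R60}, a computable algebraic field of
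characteristic $0$ with a splitting algorithm is essentially a decidable
subfield of $\Qbar$. Two such subfields are isomorphic iff an element of $\GQ$
carries one onto the other, and they are computably isomorphic iff a
computable element does so. To ask whether such a field is computably
categorical is therefore to ask whether certain existential statements about
$\GQ$ have computable witnesses.

Miller and Shlapentokh \cite{MS15} answered this question: the field is
computably categorical exactly when its orbit relation is decidable. Later work
determined the complexity of computable categoricity for all algebraic fields
\cite{HKMS15} and for all fields \cite{MPSS18}. Miller \cite{M23} then posed the
general problem about witnesses. For a Turing ideal $I$, let $\Aut{I}$ be the
group of those automorphisms of $\Qbar$ which lie in $I$. When is $\Aut{I}$ an
elementary subgroup of $\GQ$? When does it at least have the same theory? Which
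subsets of $\GQ$ are definable? He proved that if $I$ is a Scott ideal, then
$\Aut{I}$ is elementary for existential formulas, for positive formulas, and
for certain formulas combining the two. He left open whether every Turing ideal
gives elementarity for positive formulas. Block \cite{B24} studied the same
questions for other profinite groups, and constructed one whose computable
elements do not form an existentially closed subgroup.

Our purpose is to solve this problem for all first-order formulas. The main
result, Theorem \ref{thm:main}, is that $\GQ$, in the language of groups and
with two involutions as parameters, is bi-interpretable with the standard model
of second-order arithmetic. Hence the relations definable in $\GQ$ with
parameters are exactly the projective ones, and its theory is computably
isomorphic to true second-order arithmetic. Its elementary subgroups are
exactly the conjugates of the groups $\Aut{I}$ for which $I$ is an elementary
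submodel of second-order arithmetic (Theorem \ref{thm:elementary}). We classify
the residually finite models of its theory in the same way (Theorem
\ref{thm:equivalent}). In particular, there is no Turing degree $\bfd$ for
which the $\bfd$-computable automorphisms have the same theory as $\GQ$.

Some consequences do not mention computability. The theorem of Neukirch and
Uchida recovers a number field $K$ from the \emph{topological} group $G_K$. We
show that the topology may be omitted: every abstract isomorphism between
absolute Galois groups of number fields is induced by an isomorphism of fields
(Corollary \ref{cor:continuity}). Indeed, for each $K$ there is one sentence in
the language of groups whose only profinite model is $G_K$ (Theorem
\ref{thm:sentence}). So number fields with elementarily equivalent absolute
Galois groups are isomorphic.

The main difficulty is that the language of groups does not mention open sets.
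The logic for profinite groups of Cherlin, van den Dries, and Macintyre
\cite{CDM81} avoids this by taking the finite quotients as given. For
topologically finitely generated profinite groups, the theorems of Nikolov and
Segal \cite{NS07} show that subgroups of finite index are open, and Jarden and
Lubotzky \cite{JL08} deduced that such groups are determined among profinite
groups by their theories. Nies, Segal, and Tent \cite{NST21} characterized many
linear profinite groups by single sentences, partly through bi-interpretations
with rings. These results do not cover $\GQ$, which is not finitely generated
and has non-open subgroups of index $2$.

The new ingredient here is Theorem \ref{thm:clopen}. It gives one system of
equations which, as its seven parameters vary, defines every clopen subset of
the absolute Galois group of any Hilbertian field. The proof combines the
Frattini argument with wreath products, whose use over Hilbertian fields is
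well established (see \cite{FJ08,H99}). The idea of deducing continuity from
algebraically defined compact neighborhoods goes back to van der Waerden
\cite{vdW33}. We use the topological Neukirch--Uchida theorem as a known
result, and give no new proof of it.

Sections \ref{sec:background} and \ref{sec:fields} collect background on
computability and on fields. Section \ref{sec:example} treats the simplest
case, that of conjugacy and existential formulas. Sections \ref{sec:clopen} and
\ref{sec:trees} develop the tools for the general case: the definition of the
clopen sets, and the definition of isomorphism trees inside the group. The main
theorem is proved in Section \ref{sec:main} and applied to Turing ideals in
Section \ref{sec:relative}.

\section{Background in Computability and Logic}
\label{sec:background}

A \emph{Turing ideal} is a nonempty collection $I$ of subsets of $\omega$ which
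is closed under join and closed downwards under $\leq_T$. It is a \emph{Scott
ideal} if, for each $X\in I$, any two disjoint $X$-c.e.\ sets are separated by
a member of $I$. This is equivalent to the usual definition by paths through
binary trees \cite[Lemma IV.4.4]{S09}.

We write $\cN$ for the two-sorted first-order structure
$(\omega,\mathcal{P}(\omega);+,\cdot,\in)$, whose theory is \emph{true
second-order arithmetic}, and $\cN_I$ for its substructure $(\omega,I)$. A
relation is \emph{analytical} if it is definable in $\cN$ without parameters,
and \emph{projective} if it is definable there with parameters.

An \emph{interpretation} of one structure in another presents each sort of the
first as a definable set of tuples in the second, modulo a definable
equivalence relation, so that the basic relations become definable. Given
interpretations in both directions, each structure is isomorphic to a copy of
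itself obtained by composing them. The structures are \emph{bi-interpretable}
if both of these isomorphisms are definable. Once $\cN$ has been interpreted in
a group, we allow formulas about the group to use variables for numbers and
sets, since these can be eliminated effectively.

Fix a computable presentation of $\Qbar$ with domain $\omega$. Normal closures
and Galois groups of number fields can be computed from their generators; see
\cite[\S 3]{MS15} and \cite[\S 2]{M23}. In particular, every automorphism of a
finite Galois extension of $\Q$ extends to a computable automorphism of
$\Qbar$. We code an automorphism by its graph, a subset of $\omega$, and set
$$\Aut{I}=\set{\sigma\in\GQ}{\text{the graph of }\sigma\text{ lies in }I}.$$
Being the graph of an automorphism is an arithmetical property, and composition
is an arithmetical relation. The same formulas therefore define a group
$\Gal^{\cM}$ in every model $\cM$ of the theory of $\cN$, and in every $\cN_I$.
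Clearly
$$\Gal^{\cN}=\GQ\qquad\text{and}\qquad\Gal^{\cN_I}=\Aut{I}.$$

\begin{defn}
A \emph{tower} $R$ is a sequence of finite groups $H_n$ of unbounded order,
each having an initial segment of $\omega$ as its domain, together with
surjective homomorphisms $H_{n+1}\to H_n$. We write $[R]$ for the inverse
limit, and $h(n)$ for the image in $H_n$ of $h\in[R]$.
\end{defn}

Towers and the elements of their limits are coded by subsets of $\omega$. A
computable chain of finite Galois extensions with union $\Qbar$ gives a
computable tower $R_\Q$, and the natural isomorphism from $\GQ$ onto $[R_\Q]$
is arithmetical on codes. We identify these two groups. More generally, a
computable field $K$ is a c.e.\ subfield of a computable algebraic closure
\cite{R60}, so $\emptyset'$ computes minimal polynomials and finite Galois
groups over $K$. Thus if the absolute Galois group $G_K$ is infinite, it is
isomorphic to $[R_K]$ for some arithmetical tower $R_K$.

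\section{Useful Results on Fields and Groups}
\label{sec:fields}

The results of this section are known or routine. The first is the deepest fact
that we use.

\begin{thm}[Neukirch \& Uchida; see {\cite{U76}, \cite[Thm.\ 12.2.1]{NSW08}}]
\label{thm:NU}
Let $K,L\subseteq\Qbar$ be number fields. Every isomorphism of topological
groups from $G_K$ onto $G_L$ has the form $x\mapsto gxg^{-1}$, for some
$g\in\GQ$ with $g(K)=L$.
\end{thm}

\begin{lemma}
\label{lemma:involutions}
There are computable involutions $\iota,\iota'\in\GQ$ such that the identity is
the only continuous automorphism of $\GQ$ fixing both.
\end{lemma}
\begin{proof}
The real algebraic numbers have a computable presentation, and $\Qbar$ is
computably categorical \cite{FS56}. So there is a computable involution $\iota$
whose fixed field is isomorphic to the field of real algebraic numbers. That
field is rigid, and is preserved by every element commuting with $\iota$. Hence
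the centralizer of $\iota$ is $\{1,\iota\}$. Obtain $\iota'$ by conjugating
$\iota$ by a computable automorphism which moves the cube root of $2$ fixed by
$\iota$. Then $\iota'\neq\iota$, so only $1$ commutes with both. Now apply
Theorem \ref{thm:NU} with $K=L=\Q$.
\end{proof}

We fix $\iota$ and $\iota'$ for the rest of the paper. Our commutators are
$[x,y]=xyx^{-1}y^{-1}$. We use Sylow's theorems for profinite groups
\cite[\S 2.3]{RZ10}: Sylow pro-$p$ subgroups exist, they are all conjugate, and
every closed pro-$p$ subgroup lies in one of them.

For a finite group $\Gamma$, the \emph{wreath product} $W=A_5\wr\Gamma$ is the
semidirect product $B\rtimes\Gamma$. Here the \emph{base}
$B=\prod_{\gamma\in\Gamma}B_\gamma$ is a product of copies of the alternating
group $A_5$, which $\Gamma$ permutes by left translation. So if $w\in W$ has
image $\beta$ in $\Gamma$, then $wB_\gamma w^{-1}=B_{\beta\gamma}$. We call the
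groups $B_\gamma$ the \emph{factors}.

\begin{lemma}
\label{lemma:wreath}
Let $W=A_5\wr\Gamma$.
\begin{enumerate}
\item[(a)] If $w\in W$ commutes with a nontrivial element of some factor, then
$w\in B$, and hence $w^{30}=1$.
\item[(b)] Every nontrivial normal subgroup of $W$ contains $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), $w$ must normalize that factor, and $\Gamma$ permutes the factors
freely. The exponent of $A_5$ is $30$. For (b), part (a) shows that $B$ has
trivial centralizer in $W$. So a nontrivial normal subgroup $M$ satisfies
$1\neq[M,B]\subseteq M\cap B$. A nontrivial normal subgroup of $B$ contains a
factor, and therefore $M$ contains all the factors.
\end{proof}

\begin{defn}
Let $U$ be an open normal subgroup of a profinite group $G$. A \emph{wreath map
over $U$} is a continuous surjective homomorphism $\pi:G\to A_5\wr(G/U)$ whose
composition with the projection onto $G/U$ is the quotient map. We say that $G$
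has the \emph{wreath property} if there is a wreath map over every open normal
subgroup.
\end{defn}

A group with this property is infinite. Recall that a field $K$ is
\emph{Hilbertian} if, for every irreducible separable $f\in K(t_1,\ldots,t_m)[X]$
and every nonzero $g\in K[t_1,\ldots,t_m]$, there is $\vec a\in K^m$ such that
$g(\vec a)\neq0$ and $f(\vec a,X)$ is defined and irreducible. All number
fields, and indeed all infinite finitely generated fields, are Hilbertian
\cite[Ch.\ 13]{FJ08}. The next lemma is a standard construction. We include a
proof based on Maeda's theorem \cite{Ma89}, which says that for every field
$K$, the fixed field of $A_5$ permuting the variables of $K(x_1,\ldots,x_5)$ is
purely transcendental over $K$.

\begin{lemma}
\label{lemma:Hilbert}
If $K$ is Hilbertian, then $G_K$ has the wreath property.
\end{lemma}
\begin{proof}
Let $L/K$ be a finite Galois extension with group $\Gamma$, and let
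$$E=L(x_{\gamma,i}:\gamma\in\Gamma,\ 1\leq i\leq5).$$
The group $W=A_5\wr\Gamma$ acts faithfully on $E$. The factor $B_\gamma$
permutes $x_{\gamma,1},\ldots,x_{\gamma,5}$, while $\beta\in\Gamma$ acts on $L$
as given and sends $x_{\gamma,i}$ to $x_{\beta\gamma,i}$. Apply Maeda's theorem
to each block of five variables, using the same five generators over $K$ for
every block. This gives $E^B=L(y_{\gamma,i})$, with the $y_{\gamma,i}$
algebraically independent and $\beta(y_{\gamma,i})=y_{\beta\gamma,i}$.

Let $(e_k)$ be a basis of $L$ over $K$. The matrix $(\gamma(e_k))$ is
invertible, so the equations $y_{\gamma,i}=\sum_k\gamma(e_k)t_{k,i}$ have a
unique solution $\vec t$. By uniqueness $\Gamma$ fixes each $t_{k,i}$. Hence
$E^W=K(\vec t\,)$, a purely transcendental extension of $K$.

Let $\theta$ generate $E$ over $K(\vec t\,)$, with minimal polynomial $f$.
Choose a nonzero $g\in K[\vec t\,]$ so that $f$ has coefficients in
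$K[\vec t,1/g]$, its discriminant is a unit there, and the ring
$K[\vec t,1/g,\theta]$ contains $L$ and is stable under $W$. Specialize
$\vec t$ to a tuple $\vec a$ from $K$ with $g(\vec a)\neq0$ and $f(\vec a,X)$
irreducible. The ring becomes a field $M\supseteq L$ of degree $|W|$ over $K$.
The group $W$ acts on $M$, compatibly with its action on $L$, and it acts
faithfully because the roots of $f$ remain distinct. Thus $\Gal(M/K)=W$, and
restriction to $M$ is a wreath map over $G_L$.
\end{proof}

\section{A First Example}
\label{sec:example}

We begin with the formula which says that two elements are conjugate. Computably
inseparable sets serve here as they do in \cite[\S 4]{MS15}: a conjugating
element will have to choose the correct signs for certain square roots. The
additional problem is that our automorphisms must be defined on all of $\Qbar$,
and extending them must not fix any of these signs too early.

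\begin{prop}
\label{prop:conjugacy}
Let $P_0$ and $P_1$ be disjoint c.e.\ sets. There are computable
$\sigma,\tau\in\GQ$, conjugate in $\GQ$, such that every $g\in\GQ$ with
$g\sigma g^{-1}=\tau$ computes a set separating $P_0$ from $P_1$.
\end{prop}
\begin{proof}
Enumerate $P_0\cup P_1$ so that at stage $s+1$ at most one number appears, and
it is less than $s$. After stage $s$ we will have a finite Galois extension $L$
of $\Q$, elements $\sigma,\tau$ of $\Gamma=\Gal(L/\Q)$, and primes
$d_0,\ldots,d_{s-1}$ whose square roots lie in $L$. Write
$\varepsilon_n(g)=g(\sqrt{d_n})/\sqrt{d_n}$. Say that $n$ is \emph{waiting} if
$d_n$ is defined and $n$ has not yet been enumerated. We maintain two
conditions:
\begin{enumerate}
\item[(1)] $\sigma$ has odd order and is conjugate to $\tau$ in $\Gamma$.
\item[(2)] Every choice of signs $\varepsilon_n$, for the waiting $n$, is
realized by an element of the centralizer of $\sigma$ in $\Gamma$.
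\end{enumerate}
Start with $L=\Q$. Stage $s+1$ has three steps, each extending $L$, $\sigma$,
and $\tau$.

The first step is taken only if some $n$ enters some $P_i$. By (1) and (2),
some $g\in\Gamma$ with $\varepsilon_n(g)=(-1)^i$ conjugates $\sigma$ to $\tau$.
Choose an odd prime $\ell$ not dividing $|\Gamma|$, and search for a Galois
extension $M/\Q$ which contains $\sqrt{d_n}$ and has dihedral group of order
$2\ell$. Such an $M$ exists, because finite split embedding problems with
abelian kernel over a Hilbertian field have surjective solutions
\cite[\S 16.4]{FJ08}. Since $L\cap M=\Q(\sqrt{d_n})$, the group $\Gal(LM/\Q)$
consists of the pairs in $\Gamma\times\Gal(M/\Q)$ whose entries agree on
$\sqrt{d_n}$. Let $r\in\Gal(M/\Q)$ have order $\ell$, and replace $L$,
$\sigma$, $\tau$ by
$$LM,\qquad(\sigma,r),\qquad(\tau,r^{(-1)^i}).$$
Any extension of $g$ witnesses (1). The new centralizer contains $(a,1)$ for
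every $a$ in the old centralizer with $\varepsilon_n(a)=1$, and $n$ is no
longer waiting, so (2) persists. Moreover $brb^{-1}=r^{\varepsilon_n(b)}$ for
all $b\in\Gal(M/\Q)$. So from now on every conjugating element has
$\varepsilon_n=(-1)^i$.

In the second step, choose a prime $d_s$ with $\sqrt{d_s}\notin L$, adjoin this
root, and let $\sigma$ and $\tau$ fix it. This replaces $\Gamma$ by
$\Gamma\times\{\pm1\}$ and preserves both conditions.

In the third step, let $L'$ be the normal closure of the field generated by $L$
and the $s$-th element of $\Qbar$. Let $D$ be a Sylow $2$-subgroup of the
centralizer of $\sigma$. The choices of signs form a $2$-group, so $D$ still
realizes all of them. Take a subgroup $H$ of $\Gal(L'/\Q)$ which is minimal
among those mapping onto the nilpotent group $\langle\sigma\rangle\times D$. By
minimality, the kernel of this map on $H$ lies in the Frattini subgroup of $H$,
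so $H$ is nilpotent. Extend $\sigma$ to an element $\sigma'\in H$ of odd order.
Then $\sigma'$ commutes with the Sylow $2$-subgroup of $H$, which maps onto
$D$. Thus (2) holds for $\sigma'$. To preserve (1), set
$\tau'=g'\sigma'(g')^{-1}$, where $g'\in\Gal(L'/\Q)$ extends an element
conjugating $\sigma$ to $\tau$.

All of these steps are effective, so in the limit we obtain computable
$\sigma,\tau\in\GQ$. They are conjugate, by (1) and compactness. If
$g\sigma g^{-1}=\tau$, then $\set{n}{\varepsilon_n(g)=1}$ contains $P_0$ and is
disjoint from $P_1$.
\end{proof}

\begin{cor}
\label{cor:Scott}
For a Turing ideal $I$, the following are equivalent: $I$ is a Scott ideal;
$\Aut{I}$ is elementary in $\GQ$ for existential formulas; $\Aut{I}$ is
elementary in $\GQ$ for positive formulas.
\end{cor}
\begin{proof}
Miller \cite[\S 4]{M23} proved that the first condition implies the other two.
Each of those implies that elements of $\Aut{I}$ which are conjugate in $\GQ$
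are conjugate in $\Aut{I}$. Proposition \ref{prop:conjugacy}, relativized to
each $X\in I$, then shows that $I$ is a Scott ideal.
\end{proof}

\section{Clopen Sets in Galois Groups}
\label{sec:clopen}

To go beyond existential formulas, we need to recover the topology. Let
$\psi(w,c)$ be the formula
$$\exists u,v,g,h\ \bigl(w=u^{15}v^2\ \ \&\ \ uv=vu\ \ \&\ \
[gu^{15}g^{-1},c]=h^{15}\bigr).$$
In the intended solutions, $u^{15}$ is the $2$-part of $w$, and $g$ moves it
into a pro-$2$ subgroup normalized by $c$. Sylow's theorem allows a single $c$
to work for all $w$ in a given open normal subgroup.

\begin{lemma}
\label{lemma:Frattini}
Let $G$ be profinite, and let $\pi:G\to A_5\wr\Gamma$ be a continuous
surjective homomorphism with kernel $N$. There is an element $c\in G$ such
that:
\begin{enumerate}
\item[(a)] $\psi(w,c)$ holds in $G$ for every $w\in N$; and
\item[(b)] $\psi(w,c)$ fails in $G$ whenever $\pi(w)$ is an involution lying in
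one of the factors.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T$ be a Sylow pro-$2$ subgroup of $N$. Choose $c_0\in G$ so that
$\pi(c_0)$ lies in the base and has a $5$-cycle in every coordinate. Then
$c_0Tc_0^{-1}=nTn^{-1}$ for some $n\in N$. Set $c=n^{-1}c_0$. This element
normalizes $T$, and $\pi(c)=\pi(c_0)$.

For (a), let $w\in N$. The closed subgroup generated by $w$ is the direct
product of a pro-$2$ group and a group of odd supernatural order. Every element
of the first is a fifteenth power there, and every element of the second is a
square there. So $w=u^{15}v^2$, where $u$ and $v$ commute and $u$ lies in a
pro-$2$ subgroup of $N$. Choose $g\in N$ with $gug^{-1}\in T$. Since $c$
normalizes $T$, the commutator $[gu^{15}g^{-1},c]$ lies in the pro-$2$ group
$T$, and is therefore a fifteenth power.

For (b), write $\bar x$ for $\pi(x)$. Suppose that $\bar w$ is an involution in
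a factor, and that $u,v,g,h$ witness $\psi(w,c)$. Since $u$ and $v$ commute
with each other, they commute with $w$. By Lemma \ref{lemma:wreath}(a),
$\bar u^{30}=\bar v^{30}=1$. Hence
$$\bar w=\bar w^{15}=\bar u^{225}\,\bar v^{30}=\bar u^{15}.$$
Thus $j=\bar g\bar u^{15}\bar g^{-1}$ is an involution in some factor
$B_\gamma$, and
$$\bar h^{15}=[j,\bar c]=j\cdot(\bar cj\bar c^{-1})\in B_\gamma.$$
An involution in $A_5$ fixes exactly one letter, so two commuting involutions
fix the same letter. A $5$-cycle moves every letter. Therefore the involutions
$j$ and $\bar cj\bar c^{-1}$ do not commute, which means that $\bar h^{30}\neq1$.
But $\bar h$ commutes with the nontrivial element $\bar h^{15}$ of $B_\gamma$.
This contradicts Lemma \ref{lemma:wreath}(a).
\end{proof}

Now let $\vec p$ stand for seven variables $a,b_1,\ldots,b_5,c$, and define
$$\delta(z;\vec p\,):\qquad\bigwedge_{i=1}^5\psi\bigl([zaz^{-1},b_i],\,c\bigr).$$
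We write $\delta(G;\vec p\,)$ for the set of $z\in G$ satisfying this formula.
In any compact Hausdorff group this set is closed, since it is a projection of
the compact set of solutions to a system of equations.

\begin{thm}
\label{thm:clopen}
Let $G$ be a profinite group with the wreath property. Then every clopen subset
of $G$ equals $\delta(G;\vec p\,)$ for some $\vec p\in G^7$.
\end{thm}
\begin{proof}
A clopen set $C$ is the preimage of a subset $Y$ of $\Gamma=G/U$, for some open
normal subgroup $U$. Let $\pi$ be a wreath map over $U$, and take $c$ from
Lemma \ref{lemma:Frattini}. Choose $a$ so that $\pi(a)$ is an involution in the
factor $B_1$. For each letter $i\leq5$, fix a $3$-cycle $s_i\in A_5$ which
fixes $i$. Choose $b_i$ so that $\pi(b_i)$ lies in the base, with coordinate
$1$ at each $\gamma\in Y$ and coordinate $s_i$ at each $\gamma\notin Y$.

Let $z\in G$ have image $\gamma$ in $\Gamma$. Then $j=\pi(zaz^{-1})$ is an
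involution in $B_\gamma$. If $\gamma\in Y$, then $j$ commutes with every
$\pi(b_i)$. So all five commutators $[zaz^{-1},b_i]$ lie in the kernel of
$\pi$, and $\delta(z;\vec p\,)$ holds by Lemma \ref{lemma:Frattini}(a).

If $\gamma\notin Y$, let $i$ be the letter fixed by $j$. The stabilizer of $i$
in $B_\gamma$ is a copy of $A_4$, in which $j$ and $s_ijs_i^{-1}$ are distinct
involutions. Their product is the third involution of $A_4$. Thus
$\pi([zaz^{-1},b_i])$ is an involution in $B_\gamma$, and $\delta(z;\vec p\,)$
fails by Lemma \ref{lemma:Frattini}(b).
\end{proof}

\begin{cor}
\label{cor:continuity}
If $K$ is Hilbertian, then every abstract isomorphism from a compact Hausdorff
group onto $G_K$ is a homeomorphism. Consequently Theorem \ref{thm:NU} holds
for abstract isomorphisms, and every abstract automorphism of $\GQ$ is inner.
\end{cor}
\begin{proof}
Let $f:H\to G_K$ be such an isomorphism. By Lemma \ref{lemma:Hilbert} and
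Theorem \ref{thm:clopen}, each clopen subset of $G_K$ has the form
$\delta(G_K;\vec p\,)$. Its preimage is $\delta(H;f^{-1}(\vec p\,))$, which is
closed. Every closed subset of $G_K$ is an intersection of clopen sets, so $f$
is continuous. By compactness it is a homeomorphism.
\end{proof}

For any group $G$, let $\cC(G)$ be the family of those sets
$\delta(G;\vec p\,)$ whose complements also have this form. Quantification over
$\cC(G)$ is first-order. If $G$ is profinite, then all members of $\cC(G)$ are
clopen. If $G$ also has the wreath property, then $\cC(G)$ is exactly the
family of clopen sets. We next extend this to relations.

\begin{lemma}
\label{lemma:relations}
For each $k\geq1$, quantification over the clopen subsets of $G^k$ is
expressible in the language of groups, without parameters and uniformly for all
$G$ with the wreath property.
\end{lemma}
\begin{proof}
We have just done the case $k=1$. For the inductive step, it suffices to show
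that the clopen subsets of $G^{k+1}$ are exactly the sets
$$\set{(x,y,\vec z\,)}{(xax^{-1}yby^{-1},\vec z\,)\in C},$$
where $a,b\in G$ and $C\subseteq G^k$ is clopen. All of these sets are clopen,
by continuity.

Conversely, let $R\subseteq G^{k+1}$ be clopen. Membership in $R$ depends only
on the cosets of the coordinates modulo some open normal subgroup $U$. Let
$\pi$ be a wreath map over $U$, and choose $a$ and $b$ so that $\pi(a)$ and
$\pi(b)$ lie in $B_1$ and have orders $2$ and $3$. Put
$q(x,y)=\pi(xax^{-1}yby^{-1})$. If $xU\neq yU$, then $q(x,y)$ has exactly two
nontrivial coordinates, one of order $2$ at $xU$ and one of order $3$ at $yU$.
If $xU=yU$, it has exactly one nontrivial coordinate, at that coset. So
$q(x,y)$ determines the pair $(xU,yU)$, and the clopen set
$$C=\set{(w,\vec z\,)}{\exists x,y\ [\pi(w)=q(x,y)\ \&\ (x,y,\vec z\,)\in R]}$$
gives $R$.
\end{proof}

For open normal subgroups $N$ and $U$ of a profinite group $G$, write
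$\Wr(N,U)$ if $N$ is the kernel of a wreath map over $U$.

\begin{lemma}
\label{lemma:rho}
The relation $\Wr$ is expressible, uniformly for all profinite groups, using
quantifiers over elements and clopen sets. There is a sentence $\rho$ in the
language of groups which holds in a profinite group iff that group has the
wreath property.
\end{lemma}
\begin{proof}
We claim that $\Wr(N,U)$ holds iff there are open subgroups $S$ and $D$ such
that:
\begin{itemize}
\item $N\subseteq S\subseteq U$, the subgroup $S$ is normal in $U$, and
$S/N\cong A_5$;
\item every open normal subgroup of $G$ containing $S$ contains $U$;
\item $[s,gs'g^{-1}]\in N$ for all $s,s'\in S$ and all $g\notin U$; and
\item $DU=G$ and $D\cap U=N$.
\end{itemize}
Given a wreath map, take the preimages of $B_1$ and of the complement $G/U$.
Conversely, these conditions make the groups $gSg^{-1}/N$, one for each coset
$gU$, into pairwise commuting copies of $A_5$ which generate $U/N$. As $A_5$
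has trivial center, $U/N$ is their direct product. The complement
$D/N\cong G/U$ permutes them by left translation, which proves the claim.

Let $\rho_0$ say that $\cC(G)$ is nonempty, is closed under complements and
finite unions, and separates points. If a profinite group $G$ satisfies
$\rho_0$, then by compactness $\cC(G)$ contains every clopen set. Let $\rho$ be
the conjunction of $\rho_0$ with $\forall U\exists N\,\Wr(N,U)$, where $U$ and
$N$ are required to be normal subgroups and all set quantifiers range over
$\cC(G)$. A profinite model of $\rho$ then has the wreath property, and the
converse follows from Theorem \ref{thm:clopen}.
\end{proof}

\section{Arithmetic and Isomorphism Trees}
\label{sec:trees}

Throughout this section, $G$ is a profinite group with the wreath property. All
formulas will be parameter-free and independent of $G$. So far we can speak of
one finite quotient at a time. We now show that a single element can name an
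arbitrary set of finite quotients.

\begin{defn}
Call $N$ a \emph{wreath kernel} if $\Wr(N,U)$ holds for some $U$. By Lemma
\ref{lemma:wreath}(b), $U/N$ is then the least nontrivial normal subgroup of
$G/N$. So $U$ is determined by $N$, and we denote it by $N^*$. An element
$x\in G$ \emph{marks} $N$ if the cyclic group generated by $xN$ meets $N^*/N$
nontrivially. Set
$$\cA(x)=\set{N^*}{N\text{ is a wreath kernel marked by }x}.$$
\end{defn}

Notice that $x$ marks $N$ iff $x$ lies in no open subgroup $D$ with
$D\cap N^*=N$. Therefore the relation $U\in\cA(x)$ is definable.

\begin{prop}
\label{prop:marking}
Every set of open normal subgroups of $G$ equals $\cA(x)$ for some $x\in G$.
\end{prop}
\begin{proof}
Given such a set $\cA$, say that $x$ is \emph{correct at} a wreath kernel $N$
if
$$x\text{ marks }N\iff N^*\in\cA.$$
Every open normal subgroup has the form $N^*$, so it is enough to find an $x$
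which is correct at every wreath kernel. Correctness at $N$ depends only on
$xN$, so it is a clopen condition. By compactness, we need only handle finitely
many distinct wreath kernels $N_1,\ldots,N_r$. List them in order of
nondecreasing index, and suppose inductively that $x$ is correct at each $N_i$
with $i<k$. Identify $G/N_k$ with $B\rtimes\Gamma$.

First, every coset $B\gamma$, with $\gamma\in\Gamma$, contains the images of
both marking and nonmarking elements. The group generated by $\gamma$ itself
meets $B$ trivially. On the other hand, if $\gamma$ has order $m$ and
$1\neq s\in B_1$, then
$$(s\gamma)^m=\prod_{i<m}\gamma^is\gamma^{-i}$$
is a nontrivial element of $B$, because the terms lie in distinct factors.

Second, the image of $M=\bigcap_{i<k}N_i$ in $G/N_k$ contains $B$. This is
clear for $k=1$, when $M=G$. For $i<k$, our ordering ensures that
$N_i\not\subseteq N_k$, so the image of $N_i$ contains $B$ by Lemma
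\ref{lemma:wreath}(b). If two normal subgroups both have images containing $B$,
then the image of their intersection contains $[B,B]=B$. Repeating this gives
the assertion.

We may therefore multiply $x$ by an element of $M$ to make it correct at $N_k$,
without changing it modulo any earlier $N_i$.
\end{proof}

\begin{prop}
\label{prop:arithmetic}
The structure $\cN$ is interpretable in $G$. Under this interpretation,
first-order formulas can quantify over the continuous maps from $G$ onto finite
initial segments of $\omega$, and can refer to their values.
\end{prop}
\begin{proof}
We use Lemma \ref{lemma:relations} throughout. Let $E\subseteq G^2$ be clopen,
symmetric, and transitive. It is an equivalence relation on a compact set and
has open classes, so it has a finite number $\#E$ of classes. We let $E$
represent the number $\#E$. Every natural number is represented, since $G$ is
infinite.

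Any relation among the classes of two or three such equivalence relations is
induced by a clopen subset of $G^2$ or $G^3$. So we can express $\#E=\#E'$ by
saying that some clopen relation induces a bijection between the classes. We
express $\#E+\#E'=\#E''$ using two injections with complementary images, and
$\#E\cdot\#E'=\#E''$ using a ternary relation which induces a bijection from
pairs of classes onto classes. This interprets $(\omega,+,\cdot)$. The index of
an open normal subgroup $U$ is definable from $U$, being represented by
congruence modulo $U$.

Let $m_0=1$ and $m_{k+1}=60^{m_k}m_k$. This sequence is computable and strictly
increasing. By the wreath property, $G$ has an open normal subgroup of each
index $m_k$. Let $x\in G$ represent the set
$$\set{k\in\omega}{\text{some }U\in\cA(x)\text{ has index }m_k}.$$
Membership, and hence equality of the represented sets, is definable. By
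Proposition \ref{prop:marking}, every subset of $\omega$ is represented. This
interprets $\cN$.

Finally, a continuous surjection $f:G\to\{0,\ldots,m-1\}$ gives a clopen linear
preorder, with $y\preceq z$ iff $f(y)\leq f(z)$. Every clopen linear preorder
on $G$ arises from a unique such $f$. The value $f(x)$ is represented by the
clopen relation $\set{(y,z)}{y\preceq z\preceq y\ \&\ x\not\preceq y}$.
\end{proof}

\begin{cor}
\label{cor:theory}
For every Hilbertian field $K$, true second-order arithmetic is $1$-reducible
to the theory of the group $G_K$. If $K$ is also computably presentable, then
the two theories are computably isomorphic.
\end{cor}
\begin{proof}
Proposition \ref{prop:arithmetic} gives one reduction. If $K$ is computably
presentable, then $G_K\cong[R_K]$ is interpretable in $\cN$ without parameters,
which gives the other. Both can be made injective by padding, and Myhill's
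theorem applies.
\end{proof}

In \cite[\S 5]{MS15}, isomorphisms between algebraic fields are represented as
paths through a finite-branching tree, so that K\"onig's Lemma reduces their
existence to a statement about finite objects. We adapt that idea to profinite
groups. The obvious tree has infinite levels, as $G$ may map onto a given
finite group in infinitely many ways. Proposition \ref{prop:marking} lets us
restrict the kernels so that the levels become finite.

\begin{thm}
\label{thm:iso}
For each $k\geq0$ there is a formula $\Iso_k(\vec x;R,\vec h)$ with the
following property. For every $\vec x\in G^k$, every tower $R$, and every
$\vec h\in[R]^k$, it holds in $G$ iff some isomorphism of topological groups
from $G$ onto $[R]$ maps $\vec x$ to $\vec h$. Here $R$ and $\vec h$ are given
by their codes in the interpreted copy of $\cN$.
\end{thm}
\begin{proof}
Let $H_0,H_1,\ldots$ be the groups of $R$. For a set $\cA$ of open normal
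subgroups, define the \emph{isomorphism tree} $T_{\cA}$ as follows. Its nodes
at level $n$ are the continuous surjective homomorphisms $f:G\to H_n$ such
that:
\begin{itemize}
\item $f(x_i)=h_i(n)$ for each $i$; and
\item for each $m\leq n$, the kernel of the composite $G\to H_n\to H_m$ belongs
to $\cA$.
\end{itemize}
The predecessors of $f$ are these composites, for $m<n$. Let $\Iso_k$ say that
there is a $y\in G$ such that $\cA(y)$ is linearly ordered by inclusion,
$\bigcap\cA(y)=\{1\}$, and $T_{\cA(y)}$ has a node at every level. This is
first-order, by Proposition \ref{prop:arithmetic}.

Suppose that a suitable isomorphism exists. The kernels of the induced maps
$G\to H_n$ form a chain with trivial intersection. By Proposition
\ref{prop:marking} this chain is some $\cA(y)$, and so $\Iso_k$ holds.

Conversely, let $y$ witness $\Iso_k$. The chain $\cA(y)$ has at most one member
of index $|H_n|$, so each level of $T_{\cA(y)}$ is finite. K\"onig's Lemma
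gives a path $(f_n)$, and hence a continuous homomorphism $f:G\to[R]$ with
$f(\vec x)=\vec h$. Its image is dense and compact, so $f$ is surjective. Each
$U\in\cA(y)$ is comparable with every $\ker f_n$, and therefore contains
$\ker f_n$ as soon as $|H_n|>[G:U]$. Thus $\ker f\subseteq\bigcap\cA(y)=\{1\}$,
and $f$ is an isomorphism.
\end{proof}

\section{Absolute Galois Groups of Number Fields}
\label{sec:main}

\begin{thm}
\label{thm:main}
The group $\GQ$, with the parameters $\iota$ and $\iota'$, is bi-interpretable
with $\cN$.
\end{thm}
\begin{proof}
We interpret $\GQ$ in $\cN$ as $\Gal^{\cN}$. The computable elements $\iota$
and $\iota'$ are definable there. We interpret $\cN$ in $\GQ$ by Lemma
\ref{lemma:Hilbert} and Proposition \ref{prop:arithmetic}. It remains to define
the two composite isomorphisms.

Let $\Code(x,X;i,j)$ be the formula, with group variables $x,i,j$ and a set
variable $X$, which says that $X$ is the graph of an automorphism $\sigma$ of
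$\Qbar$ and that
$$\Iso_3\bigl((x,i,j);\,R_\Q,\,(\sigma,\iota,\iota')\bigr).$$
After the semicolon, $R_\Q$, $\iota$, and $\iota'$ stand for their computable
codes, which need no parameters. By Theorem \ref{thm:iso},
$\Code(x,X;\iota,\iota')$ holds in $\GQ$ iff $X$ is the graph of some $\sigma$
and some continuous automorphism of $\GQ$ fixes $\iota$ and $\iota'$ and maps
$x$ to $\sigma$. By Lemma \ref{lemma:involutions}, this happens iff $X$ is the
graph of $x$. So the isomorphism from $\GQ$ onto the copy of $\Gal^{\cN}$
interpreted in $\GQ$ is definable from $\iota$ and $\iota'$.

In the other direction, let $\cN'$ be the copy of $\cN$ interpreted in
$\Gal^{\cN}$. A tuple of automorphisms represents the number $n$ in $\cN'$ iff
it is the last term of a sequence of $n+1$ tuples, in which the first
represents zero and each later one represents the successor of the one before.
Such a sequence is coded by one subset of $\omega$, so this relation is
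definable in $\cN$. An automorphism represents the set $X$ in $\cN'$ iff, for
every $n$, the representatives of $n$ belong to it in the sense of $\cN'$
exactly when $n\in X$. So the isomorphism $\cN\to\cN'$ is definable in $\cN$.
\end{proof}

In particular, the group interprets the field $\Qbar$ together with its own
action on that field. Parameters cannot be avoided here, because $\cN$ is rigid
and $\GQ$ has nontrivial inner automorphisms. The next result shows that these
automorphisms are the only obstacle to defining an analytical relation without
parameters.

\begin{cor}
\label{cor:definable}
A subset $P$ of $\GQ^k$ is definable in the group $\GQ$ with parameters iff it
is projective. It is definable without parameters iff it is analytical and
invariant under simultaneous conjugation.
\end{cor}
\begin{proof}
The conditions are necessary, since $\GQ=\Gal^{\cN}$ and conjugation is an
automorphism. If $P$ is projective, translate its definition into the
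interpreted copy of $\cN$, and use $\Code$ to pass from elements to their
graphs. If $P$ is analytical and invariant, then Theorems \ref{thm:NU} and
\ref{thm:iso} give
$$\vec x\in P\iff(\exists\vec\sigma\in P)\ \Iso_k(\vec x;R_\Q,\vec\sigma).$$
On the right, $\vec\sigma$ ranges over codes in the interpreted copy of $\cN$,
where $P$ is definable without parameters.
\end{proof}

Theorem \ref{thm:iso} also gives a first-order form of the Neukirch--Uchida
theorem.

\begin{thm}
\label{thm:sentence}
Let $K$ be a computably presentable Hilbertian field. There is a sentence
$\theta_K$ in the language of groups which holds in a profinite group $H$ iff
$H$ is topologically isomorphic to $G_K$. If $K$ and $L$ are number fields,
then
$$G_L\models\theta_K\iff G_L\equiv G_K\iff L\cong K.$$
\end{thm}
\begin{proof}
Let $\theta_K$ be the conjunction of the sentence $\rho$ from Lemma
\ref{lemma:rho} with $\Iso_0(R_K)$, written using an arithmetical definition of
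$R_K$. It holds in $G_K$. Any profinite model $H$ has the wreath property,
because of $\rho$, and so Theorem \ref{thm:iso} applies to $H$ and gives
$H\cong[R_K]\cong G_K$. The assertion about number fields now follows from
Theorem \ref{thm:NU}.
\end{proof}

\section{Relativizing to Turing Ideals}
\label{sec:relative}

We now return to the groups $\Aut{I}$. First we check that the abstract group
determines the ideal.

\begin{lemma}
\label{lemma:ideal}
If $I$ and $J$ are Turing ideals and $\Aut{I}\cong\Aut{J}$, then $I=J$.
\end{lemma}
\begin{proof}
An element $g\in\GQ$ acts on the roots of unity of $3$-power order by an
exponent in $\Z_3^\times$, which can be written uniquely as $\pm4^{\chi(g)}$
with $\chi(g)\in\Z_3$. This defines a homomorphism $\chi$ into the additive
group $\Z_3$, and $\chi(g)$ is computable from $g$. Let $\sigma$ be a
computable automorphism which raises the ninth roots of unity to the fourth
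power. Then $\chi(\sigma)$ is a computable unit of $\Z_3$.

Let $f:\Aut{I}\to\Aut{J}$ be an isomorphism, and put $\tau=f(\sigma)$. Given
$X\in J$, let $\lambda=\sum_{m\in X}3^m\in\Z_3$. View $\lambda$ also as an
element of $\widehat{\Z}=\prod_p\Z_p$, with all other components zero. If
$\mu\in\widehat{\Z}$ is computable from $X$, then the profinite power
$\tau^\mu$ is computable from $\tau\oplus X$, and so lies in $\Aut{J}$.

Let $k_n$ be the integer $\sum_{m\in X,\,m<n}3^m$. Then
$\lambda-k_n=3^n\mu_n$ for some $X$-computable $\mu_n\in\widehat{\Z}$. Hence
$\tau^\lambda\tau^{-k_n}$ is a $3^n$-th power in $\Aut{J}$. With
$y=f^{-1}(\tau^\lambda)$, it follows that $y\sigma^{-k_n}$ is a $3^n$-th power
in $\Aut{I}$. Thus $\chi(y)\equiv k_n\chi(\sigma)\pmod{3^n}$ for every $n$, and
so $\chi(y)=\lambda\chi(\sigma)$. Therefore $X\leq_Ty$, and $X\in I$. This
proves $J\subseteq I$, and the reverse inclusion follows by symmetry.
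\end{proof}

\begin{thm}
\label{thm:elementary}
The elementary subgroups of $\GQ$ are exactly the conjugates of the groups
$\Aut{I}$ with $\cN_I\preceq\cN$. For every Turing ideal $I$,
$$\Aut{I}\preceq\GQ\iff\cN_I\preceq\cN.$$
\end{thm}
\begin{proof}
If $\cN_I\preceq\cN$, then $\Gal^{\cN_I}\preceq\Gal^{\cN}$, since the same
formulas define both groups. Conjugates of elementary subgroups are also
elementary.

Conversely, let $H\preceq\GQ$. By Corollary \ref{cor:definable}, the conjugacy
class of the pair $(\iota,\iota')$ is definable without parameters, so $H$
contains a pair in this class. After conjugating $H$, we may assume that
$\iota,\iota'\in H$. The numbers and sets which have representatives in $H$,
under the interpretation of Proposition \ref{prop:arithmetic}, form an
elementary substructure of $\cN$. It contains every number, and its sets form a
Turing ideal $I$. The formula $\Code(x,X;\iota,\iota')$ defines the bijection
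between automorphisms and their graphs, using parameters from $H$. By
elementarity, $x\in H$ iff the graph of $x$ lies in $I$. Thus $H=\Aut{I}$.

Finally, if $\Aut{I}\preceq\GQ$, then it is conjugate to some $\Aut{J}$ with
$\cN_J\preceq\cN$, and $I=J$ by Lemma \ref{lemma:ideal}.
\end{proof}

\begin{thm}
\label{thm:equivalent}
A residually finite group is elementarily equivalent to $\GQ$ iff it is
isomorphic to some $\Aut{J}$ with $\cN_J\equiv\cN$. For every Turing ideal $I$,
$$\Aut{I}\equiv\GQ\iff\cN_I\equiv\cN.$$
\end{thm}
\begin{proof}
If $\cN_J\equiv\cN$, then $\Gal^{\cN_J}\equiv\Gal^{\cN}$. Conversely, let $H$
be residually finite with $H\equiv\GQ$. The formulas of Proposition
\ref{prop:arithmetic} interpret in $H$ a structure $\cM\equiv\cN$. There is a
first-order sentence saying that, for some $i$ and $j$, the formula
$\Code(x,X;i,j)$ defines an isomorphism from the whole group onto the group
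$\Gal$ of the interpreted structure. It holds in $\GQ$, hence in $H$. So
$H\cong\Gal^{\cM}$.

The structure $\cN$ satisfies the sentence saying that, for every $n$, some
nonidentity automorphism of $\Qbar$ is a $k$-th power for all $k$ with
$1\leq k\leq n$. (Take $\sigma^{n!}$, where $\sigma$ has infinite order.) Here
powers are defined in $\cN$ by iteration, and for each standard $k$ the theory
of $\cN$ says that this agrees with the $k$-fold product. If $\cM$ had a
nonstandard number, then $H$ would have a nonidentity element which is a $k$-th
power for every standard $k\geq1$. That element would be trivial in every
finite quotient of $H$, contrary to residual finiteness. So the numbers of
$\cM$ are standard. By extensionality and comprehension, $\cM\cong\cN_J$ for a
Turing ideal $J$, and hence $H\cong\Aut{J}$.

Each $\Aut{I}$ is residually finite, being a subgroup of a profinite group. The
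last assertion therefore follows from the first and Lemma \ref{lemma:ideal}.
\end{proof}

\begin{cor}
\label{cor:degrees}
For no Turing degree $\bfd$ is the group of $\bfd$-computable automorphisms of
$\Qbar$ elementarily equivalent to $\GQ$. Neither is the group of arithmetical
automorphisms, although the arithmetical sets form a Scott ideal.
\end{cor}
\begin{proof}
If $\cN_I\equiv\cN$, then $I$ is closed under the Turing jump. It also contains
$\emptyset^{(\omega)}$, which is the unique set satisfying a certain
arithmetical formula.
\end{proof}

\section{Further Notes}
\label{sec:notes}

Corollary \ref{cor:Scott} and Theorem \ref{thm:elementary} identify the ideals
which give elementarity for existential formulas and for all formulas. We have
not counted the quantifiers in our interpretations, and so we do not know the
exact condition at each intermediate level. Nor do our arguments decide whether
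the parameter-free existential theory of $\GQ$ is decidable. The full theory,
on the other hand, depends on set theory. The statement that every subset of
$\omega$ is constructible is a sentence about $\cN$. Proposition
\ref{prop:arithmetic} translates it into a sentence of group theory whose truth
in $\GQ$ is independent of ZFC, provided that ZFC is consistent.

Miller and Shlapentokh observed in \cite{MS15} that their criterion, since it
mentions decidability, is less structural than earlier criteria for computable
categoricity. A similar caution applies to the sentence $\theta_\Q$. It
characterizes $\GQ$ among all profinite groups, but it does so by describing an
algorithm which lists the finite Galois groups over $\Q$. It gives no new
information about which groups occur on that list. Our undecidability result
also says nothing about the theory of $\GQ$ in the logic of \cite{CDM81}, where
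each quantifier ranges over quotients of bounded order. The interpretation of
arithmetic depends on having one formula $\delta$ for quotients of all orders.

\begin{thebibliography}{99}

\bibitem{B24} J.\ Block, Elementarity of subgroups and complexity of theories
for profinite groups, arXiv:2405.00840.

\bibitem{CDM81} G.\ Cherlin, L.\ van den Dries, \& A.\ Macintyre, Decidability
and undecidability theorems for PAC-fields, \emph{Bull.\ Amer.\ Math.\ Soc.}
\textbf{4} (1981).

\bibitem{FJ08} M.D.\ Fried \& M.\ Jarden, \emph{Field Arithmetic}, third
edition (Springer, 2008).

\bibitem{FS56} A.\ Fr\"ohlich \& J.C.\ Shepherdson, Effective procedures in
field theory, \emph{Philos.\ Trans.\ Roy.\ Soc.\ London Ser.\ A} \textbf{248}
(1956).

\bibitem{H99} D.\ Haran, Hilbertian fields under separable algebraic
extensions, \emph{Invent.\ Math.} \textbf{137} (1999).

\bibitem{HKMS15} D.\ Hirschfeldt, K.\ Kramer, R.\ Miller, \& A.\ Shlapentokh,
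Categoricity properties for computable algebraic fields, \emph{Trans.\ Amer.\
Math.\ Soc.} \textbf{367} (2015); arXiv:1111.1211.

\bibitem{JL08} M.\ Jarden \& A.\ Lubotzky, Elementary equivalence of profinite
groups, \emph{Bull.\ London Math.\ Soc.} \textbf{40} (2008).

\bibitem{Ma89} T.\ Maeda, Noether's problem for $A_5$, \emph{J.\ Algebra}
\textbf{125} (1989).

\bibitem{M23} R.\ Miller, Computability for the absolute Galois group of $\Q$,
arXiv:2307.08935.

\bibitem{MPSS18} R.\ Miller, B.\ Poonen, H.\ Schoutens, \& A.\ Shlapentokh, A
computable functor from graphs to fields, \emph{J.\ Symbolic Logic} \textbf{83}
(2018); arXiv:1510.07322.

\bibitem{MS15} R.\ Miller \& A.\ Shlapentokh, Computable categoricity for
algebraic fields with splitting algorithms, \emph{Trans.\ Amer.\ Math.\ Soc.}
\textbf{367} (2015); arXiv:1111.1205.

\bibitem{NSW08} J.\ Neukirch, A.\ Schmidt, \& K.\ Wingberg, \emph{Cohomology of
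Number Fields}, second edition (Springer, 2008).

\bibitem{NST21} A.\ Nies, D.\ Segal, \& K.\ Tent, Finite axiomatizability for
profinite groups, \emph{Proc.\ London Math.\ Soc.} \textbf{123} (2021);
arXiv:1907.02262.

\bibitem{NS07} N.\ Nikolov \& D.\ Segal, On finitely generated profinite
groups, I: strong completeness and uniform bounds, \emph{Ann.\ of Math.}
\textbf{165} (2007).

\bibitem{R60} M.\ Rabin, Computable algebra, general theory and theory of
computable fields, \emph{Trans.\ Amer.\ Math.\ Soc.} \textbf{95} (1960).

\bibitem{RZ10} L.\ Ribes \& P.\ Zalesskii, \emph{Profinite Groups}, second
edition (Springer, 2010).

\bibitem{S09} S.G.\ Simpson, \emph{Subsystems of Second Order Arithmetic},
second edition (Cambridge University Press, 2009).

\bibitem{U76} K.\ Uchida, Isomorphisms of Galois groups, \emph{J.\ Math.\ Soc.\
Japan} \textbf{28} (1976).

\bibitem{vdW33} B.L.\ van der Waerden, Stetigkeitss\"atze f\"ur halbeinfache
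Liesche Gruppen, \emph{Math.\ Z.} \textbf{36} (1933).

\end{thebibliography}

\end{document}
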